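\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}\newcommand{\bG}{\mathbf G}\newcommand{\y}{\mathbf y}
\newcommand{\sa}{\mathsf a}\newcommand{\sn}{\mathsf n}
\newcommand{\ve}{\varepsilon}\newcommand{\1}{\mathbf 1}
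\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\title[Cubic forms of Hermitian type]{Manin's conjecture at the square-root barrier:\\ cubic forms of Hermitian type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11D25, 11E39, 11P55, 11T23, 14J35, 37A17)}

\begin{document}

\begin{abstract}
We prove Manin's conjecture for a two-parameter family of cubic fourfolds whose main term is no larger than the square-root barrier of the circle method. We also determine which cubic fourfolds have exponential sums with better than square-root cancellation.
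\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cubic hypersurfaces $X\subset\PP^{n-1}$ over $\QQ$ are a basic testing ground for the circle method. When the singularities are mild, Manin's conjecture \cite{FMT} predicts about $cB^{n-3}(\log B)^{b-1}$ rational points of height at most $B$, once accumulating subsets are removed, and Peyre \cite{Pe} has given a recipe for $c$. The method reaches smooth hypersurfaces for $n\ge9$, by work of Hooley \cite{Ho}. Bonolis, Browning, Glas and Wang \cite{BBGW} have recently used it to find a rational point on every cubic hypersurface with $n\ge10$.

At $n=6$ one meets the \emph{square-root barrier}. A Weyl sum with $B^6$ terms is typically of size $B^3$, and this is the size of the main term when $b=1$. Wang \cite{Wa} treats the Fermat cubic fourfold under strong hypotheses on $L$-functions. The first unconditional treatment of a cubic fourfold by the circle method is due to Browning, Munshi and Wang \cite{BMW}. They prove an asymptotic formula of the shape $cB^3\log B+O(B^3(\log B)^\ve)$ for a weighted count of solutions to
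\begin{equation}\label{eq:BMW}
x_1y_1^2+x_2y_2^2+x_3y_3^2=0.
\end{equation}
Their error term exceeds $B^3$, so the logarithm in the main term is essential. In this paper we treat a family with $b=1$.

Let $K$ be a quadratic field, real or imaginary, with ring of integers $\cO$, discriminant $d_K$ and character $\chi$. Let $\cH$ be the nine-dimensional $\QQ$-space of $3\times3$ Hermitian matrices over $K$, and let $\cH(\ZZ)$ consist of those with entries in $\cO$. We write $M^\#$ for the adjugate of $M$. For a subspace $L\subset\cH$, let $L^\perp$ be its orthogonal complement under $\tr(AM)$, and let $L'$ be the span of $\{A^\#:A\in L^\perp\}$.

\begin{definition}
We call $L$ \emph{regular} if $\dim L=6$ and the determinant is a non-singular ternary cubic form on $L^\perp$. We call $L$ \emph{general} if both $L$ and $L'$ are regular.
\end{definition}

Let $L$ be general and let $X\subset\PP(L)=\PP^5$ be the cubic fourfold
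\[
\det M=0 .
\]
It is singular along a smooth sextic curve of genus one. Over $\CC$ these fourfolds have two moduli, and every cubic fourfold singular along an elliptic normal sextic is determinantal \cite[\S6]{La}.

Fix any norm on $L\otimes\RR$. The height of a point of $X(\QQ)$ is the norm of a primitive representative in $L(\ZZ)=L\cap\cH(\ZZ)$. A matrix $M$ of rank two induces a non-degenerate binary Hermitian form, whose determinant $\disc M$ is defined up to norms. For each place $v$ let $\iota_v(M)$ be the Hilbert symbol $(d_K,-\disc M)_v$, and put
\[
\sigma_v^+=\int \mathrm d\omega_v,\qquad \sigma_v^-=\int\iota_v(M)\,\mathrm d\omega_v .
\]
Here $\omega_v$ is the Leray measure on the cone $\det M=0$ in $L\otimes\QQ_v$. The integrals run over $\|M\|\le1$ if $v=\infty$, and over primitive $M\in L(\ZZ_p)$ if $v=p$. Our main result is as follows.

\begin{theorem}\label{t:main}
Let $L$ be general. There is a dense open subset $U\subset X$ such that the number of points of $U(\QQ)$ with height at most $B$ is $(c+o(1))B^3$ as $B\to\infty$, where
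\[
c=\frac{L(1,\chi)}2\left(\sigma_\infty^+\prod_p\Big(1-\frac{\chi(p)}p\Big)\sigma_p^+
+\sigma_\infty^-\prod_p\Big(1-\frac{\chi(p)}p\Big)\sigma_p^-\right)>0 .
\]
\end{theorem}

The set $U$ is described in Section~\ref{s:geom}, where we also check that $c$ is Peyre's constant. The second product comes from a Brauer class on the smooth locus.

\begin{example}\label{ex}
For every integer $t$ that is not a square, Theorem~\ref{t:main} applies to
\[
\sum_{i=1}^3(x_iy_i^2-tx_i^3)=x_1x_2x_3+2y_1y_2y_3+2t(y_1x_2x_3+x_1y_2x_3+x_1x_2y_3).
\]
\end{example}

The argument of \cite{BMW} rests on a property of the sums
\[
S_p(\mathbf b)=\sum_{a\in\FF_p^\times}\sum_{\mathbf x\in\FF_p^6}e_p(aF(\mathbf x)+\mathbf b.\mathbf x).
\]
A cubic form $F$ in six variables has \emph{property $(\diamond)$} if there is a non-zero $G\in\ZZ[\mathbf b]$ such that $S_p(\mathbf b)\ll p^3$ whenever $p\nmid G(\mathbf b)$. Square-root cancellation would only give $p^{7/2}$. Browning, Munshi and Wang ask exactly which forms have this property. We answer their question.

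\begin{theorem}\label{t:diamond}
An absolutely irreducible cubic form $F\in\ZZ[x_1,\dots,x_6]$ has property $(\diamond)$ if and only if the complex fourfold $F=0$ is covered by planes.
\end{theorem}

In particular the fourfolds of Theorem~\ref{t:main} have property $(\diamond)$. They are covered by two families of planes, which are conjugate over $\QQ$.

Let us compare Theorem~\ref{t:main} with earlier work. Besides \eqref{eq:BMW}, Manin's conjecture is known for toric cubic fourfolds \cite{BT}, for the senary cubic of Blomer, Br\"udern and Salberger \cite{BBS}, and for the chordal cubic \cite{Sch,Der}. Each of these has an infinite automorphism group. As far as we know, Theorem~\ref{t:main} gives the first cases of the conjecture for cubic fourfolds with finite automorphism group.

\begin{remark}
We obtain no rate of convergence in Theorem~\ref{t:main}. The theorem also leaves out degenerate determinantal fourfolds, such as those singular along three conics.
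\end{remark}

We end with a description of the proof. A singular Hermitian matrix is the Gram matrix of three vectors in a binary Hermitian space $V$. For each $V$ the condition $M\in L$ becomes a system of three quadrics in twelve variables. Kim and Yeon \cite{KY} have recently used heights of lattices to handle $R$ quadrics in at least $4R+1$ variables. We have exactly $4R$ variables, so the minor arcs are not small in absolute value, and we must show that they cancel. To do so we view the generating function as a theta function on $\SU(3,3)$ and apply theorems of Ratner \cite{Ra} and Shah \cite{Sh2}. This use of theta functions goes back to Marklof \cite{Ma}.

The main difficulty is that infinitely many spaces $V$ each carry a positive proportion of the points, and equidistribution gives no uniformity in $V$. We therefore need a sieve for points that reduce to the singular curve modulo a large integer, and it cannot lose any unbounded function of $B$. This is Proposition~\ref{p:tail}. It depends on a bound for three quadrics that is uniform in the underlying lattice. We prove that bound by the method of Eskin, Margulis and Mozes \cite{EMM}. Invariant subspaces are treated in the spirit of Benoist and Quint \cite{BQ}, and the sharp exponent comes from a repulsion inequality like that of Rydin Myerson \cite{RM}.

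Finally, the second Euler product arises because $\Un(V)$ has Tamagawa number two. Related phenomena appear in work of Borovoi and Rudnick \cite{BR} and of Lindqvist \cite{Li}.

\section{The geometry and the leading constant}\label{s:geom}

Fix a basis $A_1,A_2,A_3\in\cH(\ZZ)$ of $L^\perp$. Put $A_\alpha=\sum\alpha_jA_j$ and $\Delta(\alpha)=\det A_\alpha$. Since $\partial_j\Delta=\tr(A_jA_\alpha^\#)$, regularity means that
\begin{equation}\label{eq:reg}
\alpha\ne0,\ \Delta(\alpha)=0\quad\Longrightarrow\quad \operatorname{rank}A_\alpha=2\ \text{ and }\ A_\alpha^\#\notin L .
\end{equation}
Over $\CC$ the space $\cH$ becomes the space of all $3\times3$ matrices. A vector $u\in K^3$ becomes a pair $(a,b)$ of vectors, with $uu^*=ab^{\mathsf T}$ and $Au=(Aa,A^{\mathsf T}b)$. Let $\Sigma\subset\PP(L)$ and $\Sigma'\subset\PP(L')$ be the schemes defined by $M^\#=0$.

\begin{lemma}\label{l:geom}
Let $L$ be regular.
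\begin{enumerate}
\item[(i)] $\Sigma$ is a smooth irreducible sextic curve of genus one that spans $\PP(L)$. Each of the maps $ab^{\mathsf T}\mapsto a$ and $ab^{\mathsf T}\mapsto b$ embeds it as a plane cubic.
\item[(ii)] $X$ is smooth away from $\Sigma$, and has transversal ordinary double points along $\Sigma$.
\item[(iii)] For $u\ne0$ the map $\alpha\mapsto A_\alpha u$ has rank at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $\Sigma$ is cut out in $\PP^2\times\PP^2$ by the three forms $b^{\mathsf T}A_ja$. At a point where they fail to be transverse we have $A_\alpha a=A_\alpha^{\mathsf T}b=0$ for some $\alpha\ne0$. Then $A_\alpha^\#$ is a multiple of $ab^{\mathsf T}\in L$, contrary to \eqref{eq:reg}. Thus $\Sigma$ is a smooth linear section of the Segre variety. The fibres of either projection are linear and cannot be lines, and (i) follows. The gradient of the determinant is $M^\#$, and $L^\perp$ contains no matrix of rank one. Together with transversality this gives (ii). If (iii) failed, then $\Delta$ would vanish on a line.
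\end{proof}

For non-zero $u\in K^3$ put
\[
\ell_u=\{uw^*+wu^*:w\in K^3\}\cap L .
\]
We call $u$ \emph{degenerate} if $A_\alpha u=0$ for some $\alpha\ne0$. The equations for $w$ are $\Tr(w^*A_ju)=0$. Hence $\PP(\ell_u)\subset X$ is a line if $u$ is non-degenerate, and a plane otherwise. These planes belong to a one-parameter family, indexed by the curve $\Delta=0$. We define $U$ by removing from $X$ the closure of the union of this family, and the secant variety of $\Sigma$. Both have dimension at most three.

\subsection*{Peyre's constant}
Over $K$ the pairs $(M,a)$ with $Ma=0$ form a $\PP^2$-bundle over $\PP^2$, which is a small resolution of $X$. Let $H$ be the hyperplane class of $X$, and let $H_1$ be that of the base. Then $H,H_1$ is a basis of the geometric Picard group of $X^\circ=X\setminus\Sigma$. Since $M^\#$ is quadratic in $M$, conjugation sends $H_1$ to $2H-H_1$. Thus
\[
\Pic X^\circ_{\overline\QQ}\cong\ZZ\oplus\ZZ(\chi).
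\]
The invariant part has rank one, Peyre's $\alpha$-constant is $\frac13$, and his $\beta$-constant is $2$.

The resolution is an isomorphism on $H^i$ for $i\ge6$. Deligne's bounds \cite{De} therefore give $\#X(\FF_p)=p^4+(1+\chi(p))p^3+O(p^{5/2})$. By Lemma~\ref{l:geom}(ii) each $\sigma_v^+$ is finite, and primitive matrices reducing to $\Sigma$ have measure $O(p^{-2})$. On all other primitive matrices $\iota_p=1$, if $p\nmid d_K$. Hence
\begin{equation}\label{eq:sigma}
\sigma_p^\pm=1+\chi(p)/p+O(p^{-3/2}),\qquad \sigma_p^+-\sigma_p^-=O(p^{-2}),
\end{equation}
and the products in Theorem~\ref{t:main} converge absolutely.

The local Tamagawa volumes of $X^\circ$ are $\frac32\sigma_\infty^+$ and $(1-1/p)^{-1}\sigma_p^+$. The convergence factors are $(1-1/p)(1-\chi(p)/p)$. Modulo constants, the algebraic Brauer group is generated by $(d_K,-\disc M)$, and the adelic points orthogonal to it have indicator function $\frac12(1+\prod_v\iota_v)$. Multiplying their volume by $\alpha\beta=\frac23$ gives the constant $c$.

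\subsection*{The example}
For $a\in\QQ$, $b\in K$ and $c=\bar b$, take
\[
A_\alpha=\begin{pmatrix}a\alpha_1&b\alpha_3&c\alpha_2\\ c\alpha_3&a\alpha_2&b\alpha_1\\ b\alpha_2&c\alpha_1&a\alpha_3\end{pmatrix},
\qquad \Delta=(a^3+b^3+c^3)\alpha_1\alpha_2\alpha_3-abc\sum_i\alpha_i^3 .
\]
Suppose that $a^3,b^3,c^3$ are distinct and non-zero. On computing $A_\alpha^\#$, one finds that $L'$ is the space attached to the point $(a(b^3-c^3):b(c^3-a^3):c(a^3-b^3))$. This point lies on the same member of the Hesse pencil as $(a:b:c)$. So $L$ is general if $(a^3+b^3+c^3)^3\ne27(abc)^3$. Example~\ref{ex} is the case $a=-1$, $b=1/(2\sqrt t)$. There $M$ has diagonal entries $x_i$, and $M_{32},M_{13},M_{21}$ are the numbers $y_i+x_i\sqrt t$.

\section{Setting up the circle method}\label{s:setup}

\subsection*{Notation}
Implied constants may depend on $K$, $L$ and $\ve$, and $\delta>0$ is a small constant that may change from line to line. We write $x\sim X$ for $X\le x<2X$. Let $K^1$ be the torus of elements of norm one. We fix a compact set $\Omega^1$ with $K^1(\Ad)=K^1(\QQ)\Omega^1$. We also fix a finite set of places $\cS$, containing $\infty$ and the primes dividing $2d_K$. We take it so large that the $\cS$-integers of $K$ form a principal ideal domain, that $\Omega^1$ is integral outside $\cS$, and that \eqref{eq:reg} and Lemma~\ref{l:geom} hold for $L$ and $L'$ modulo every $p\notin\cS$.

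For a sublattice $W$ of a Euclidean lattice $\Lambda$, let $v_W$ be the exterior product of a basis. The \emph{height} of $\Lambda$ is $\hgt(\Lambda)=\max_W\|v_W\|^{-1}\ge1$. If $\lambda_i$ are the successive minima, then
\[
\hgt(\Lambda)\asymp\prod_i\max(1,\lambda_i^{-1})\asymp\#\{x\in\Lambda:|x|\le1\}.
\]

\subsection*{Gram matrices}
Let $(V,h)$ be a non-degenerate binary Hermitian space over $K$, and write $h(y)=h(y,y)$. For $\y\in V^3=K^3\otimes_KV$ put
\[
M(\y)=(h(y_i,y_j)),\qquad q_j(\y)=\tr(A_jM(\y)).
\]
Thus $M(\y)\in L$ if and only if $q(\y)=0$. If $h=\diag(1,e)$ and $\y=(u,w)$ with $u,w\in K^3$, then
\begin{equation}\label{eq:gram}
M(\y)=uu^*+eww^*,\qquad M(\y)^\#=e\,\overline{(u\times w)}\,(u\times w)^{\mathsf T}.
\end{equation}
Every $M$ of rank two equals $M(\y)$ for a unique isometry class $V$, which we call its \emph{type}. The group $\Un(V)$ acts simply transitively on the possible $\y$.

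At a place $v$, completing the square writes $M$ as a sum of two rank one matrices of size $O(|M|_v)$. There are finitely many classes modulo norms, so we may choose $\y\in V_v^3$ with
\begin{equation}\label{eq:lift}
M(\y)=M,\qquad |\y|_v\ll_v|M|_v^{1/2}.
\end{equation}
This is uniform for $h=\pm\diag(1,e)$ with $e$ in a compact subset of $\QQ_v^\times$.

The variety $q(\y)=0$ is smooth wherever $M(\y)\ne0$. Indeed, if $A_\alpha\y=0$ with $\alpha\neq0$, then $M(\y)$ is a multiple of $A_\alpha^\#$, and \eqref{eq:reg} applies. The variety has dimension nine, and its part where $M(\y)$ has rank one has dimension seven.

\subsection*{The group}
Let $\bG=\SU(3,3)$ be the special unitary group of the form $\xi^*\eta-\eta^*\xi$ on $K^3\oplus K^3$. It also acts on $V^3\oplus V^3$. For $N\in\cH\otimes\RR$ and $T>0$, the connected group $\bG(\RR)$ contains
\[
\sn(N)(\xi,\eta)=(\xi,\eta+N\xi),\quad \sn^-(N)(\xi,\eta)=(\xi+N\eta,\eta),\quad \sa_T(\xi,\eta)=(\xi/T,T\eta).
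\]
We put $\sn_\alpha=\sn(A_\alpha)$, so that $\sa_T\sn_\alpha=\sn_{T^2\alpha}\sa_T$. If $\Delta(\alpha)\ne0$, then $\sn(\RR A_\alpha)$ and $\sn^-(\RR A_\alpha^\#)$ generate a subgroup $G_\alpha\cong\SL_2(\RR)$ that contains every $\sa_T$.

\begin{lemma}\label{l:lie}
The Lie algebras of $\sn(L^\perp)$ and $\sn^-(L')$ generate that of $\bG$.
\end{lemma}

\begin{proof}
We work over $\CC$. After conjugating by a block diagonal matrix, we may assume that $A_1=1$. The Weyl element of the corresponding $\SL_2$ normalises the generated algebra. So the algebra meets the two off-diagonal blocks in the same space $J$, and $J\supset L'$. Double brackets with $1$ show that $J$ is closed under $(x,y)\mapsto xy+yx$. By the Cayley--Hamilton theorem it is closed under $x\mapsto x^\#$.

The Segre variety is arithmetically Cohen--Macaulay, and $\PP(L')$ meets it properly. Hence the nine $2\times2$ minors stay linearly independent on $L'$. It follows that $J$ contains all matrices, which is enough.
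\end{proof}

\subsection*{Weyl differencing}
Call a norm on $V_\RR$ \emph{admissible} if some isometry from $V_\RR$ to a space $\diag(\pm1,\pm1)$ carries it to the standard norm. For a lattice $\Gamma\subset V^3$, let $\Gamma^*$ be its dual under $\Tr\sum_ih(y_i,y_i')$. We put
\[
H_\Gamma(T,\alpha)=\hgt\big(\sa_T\sn_\alpha(\Gamma\oplus\Gamma^*)\big),\qquad H_0(T,\alpha)=\hgt(\sa_T\sn_\alpha\cO^6).
\]
Let $\phi\in C_c^\infty(V_\RR^3)$. Squaring and applying Poisson summation gives
\begin{equation}\label{eq:weyl}
\sum_{\y\in\y_0+\Gamma}\phi(\y/T)e(\alpha.q(\y))\ll_\phi\frac{T^6H_\Gamma(T,\alpha)^{1/2}}{(\det\Gamma)^{1/2}} .
\end{equation}
The lattice $\Gamma\oplus\Gamma^*$ is commensurable with two copies of $\cO^6$. For fixed $\Gamma$, the right hand side is therefore $O(T^6H_0(T,\alpha))$.

\section{Lines and isotropic planes}

In this section $\cO^3$ is a lattice of rank six over $\ZZ$. For $u\ne0$ let $\Lambda_u=\cO^3\cap\{A_\alpha u:\alpha\in\QQ^3\}$. For non-degenerate $u$ put
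\[
D_v(u)=\sup_{0\ne\alpha\in\QQ_v^3}\frac{|\alpha|_v|u|_v}{|A_\alpha u|_v},\qquad D(u)=\prod_vD_v(u).
\]
By Lemma~\ref{l:geom}(iii), the two largest singular values of $\alpha\mapsto A_\alpha u$ at $v$ have order $|u|_v$, and they equal $|u|_v$ if $v\notin\cS$. For primitive non-degenerate $u$ we deduce that
\begin{equation}\label{eq:detu}
\det\Lambda_u\asymp|u|^3/D(u).
\end{equation}
In each $K$-line we choose a shortest non-zero vector of $\cO^3$, and call it \emph{reduced}. Its entries generate an ideal of bounded norm, and its two conjugates have comparable size.

\begin{lemma}\label{l:D}
Let $S\ge1$.
\begin{enumerate}
\item[(i)] There are $O(S^{2+\ve})$ degenerate $u\in\cO^3$ with $|u|\le S$. The primitive ones have $\det\Lambda_u\gg|u|$.
\item[(ii)] The sum of $D(u)^{21/20}$ over non-degenerate $u\in\cO^3$ with $|u|\le S$ is $O(S^6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A_\alpha u=0$ with $\alpha\in\ZZ^3$ primitive. By \eqref{eq:reg}, the matrix $A_\alpha^\#$ has size $\asymp|\alpha|^2$ and bounded content. It is proportional to $uu^*$, so $|\alpha|\ll|u|$. The curve $\Delta=0$ has genus one, and so has $O(S^\ve)$ rational points of height $O(S)$. Each gives $O(S^2)$ vectors $u$. For primitive $u$, Lemma~\ref{l:geom}(iii) gives $\det\Lambda_u\asymp|u|^2/|\alpha|\gg|u|$.

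(ii) Write $u=\lambda u_0$ with $u_0$ reduced. Then $\lambda$ lies in a fixed fractional ideal, and $|u|\asymp|\lambda||u_0|$. In terms of operator norms we have $D_v(\lambda u_0)\le|\lambda|_v|\lambda^{-1}|_vD_v(u_0)$. Since $\lambda^{-1}=\bar\lambda/\Nm\lambda$, the product formula gives $D(u)\ll|\lambda|^2D(u_0)$. As $\sum_\lambda|\lambda|^{21/10-6}$ converges, it suffices to treat reduced $u$. We give two bounds for the number of these with $D(u)\sim D$.

By Hensel's lemma and \eqref{eq:reg}, $u$ lies within $O(|u|_v/D_v(u))$ of $\ker A_\alpha$, for some non-zero $\alpha\in\QQ_v^3$ with $\Delta(\alpha)=0$. The implied constant is $1$ outside $\cS$. Fix $d=\prod_pD_p(u)$ and let $e=D/d$. Then $u$ lies in one of $O(d^{1+\ve})$ submodules of $\cO^3$ with index $\asymp d^4$. It also lies within $O(S/e)$ of one of $O(e)$ real kernels. This gives $O(D^{2+\ve})$ pairs of an $\cO$-lattice and a convex body.

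The successive minima of such a pair have orders $\mu_1,\mu_1,\mu_2,\mu_2,\mu_3,\mu_3$, where $(\mu_1\mu_2\mu_3)^2\asymp D^4/S^6$. The cross product of two $K$-independent lattice vectors has length $\gg d$, whence $\mu_1\mu_2S^2/e\gg d$. So the number of reduced $u$ is
\[
\ll D^{2+\ve}(1+S^4/D^2+S^6/D^4).
\]
This is satisfactory when $D\le S^{15/8}$.

For larger $D$, let $q'(u)$ be the triple of forms $u^*Au$ attached to a basis of $L'^\perp$. It vanishes on each $\ker A_\alpha$. Conversely, $\Sigma'$ is irreducible and so equals the curve $\{A_\alpha^\#:\Delta(\alpha)=0\}$. Thus $q'(u)\ne0$ for non-degenerate $u$. We have $|q'(u)|_v\ll|u|_v^2/D_v(u)$, so the projective point $[q'(u)]$ has height $O(S^2/D)$.

Fixing this point gives two equations in $\PP^2\times\PP^2$. They define a surface with $\Sigma'$ as a hyperplane section, so the surface is irreducible. Hence $u$ lies on an irreducible affine variety of dimension four and degree four. By Pila \cite{Pi}, an irreducible affine variety of dimension $k$ and degree $r$ has $O(S^{k-1+1/r+\ve})$ integer points of size $S$, uniformly in its coefficients. The number of $u$ is therefore $O((S^2/D)^3S^{7/2})$, which is satisfactory when $D>S^{15/8}$.
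\end{proof}

Put $\langle u,w\rangle=\Tr(\sqrt{d_K}\,u^*w)$. This form is alternating, and so are the forms $\langle w,A_ju\rangle$. A two-dimensional $\QQ$-subspace $z\subset K^3$ is an \emph{isotropic plane} if the latter three forms vanish on it. Its height is $H(z)=\det(z\cap\cO^3)$.

\begin{lemma}\label{l:planes}
There are $O(H^3)$ isotropic planes of height at most $H$.
\end{lemma}

\begin{proof}
Such a plane contains a primitive $u\in\cO^3$ with $|u|\ll H^{1/2}$. The planes through $u$ correspond to primitive vectors of the lattice $\{u\wedge w:w\in\cO^3,\ \langle w,\Lambda_u\rangle=0\}$.

If $u$ is non-degenerate, this lattice has rank two and determinant $\asymp|u|\det\Lambda_u$. It contributes $O(1+H^2D(u)/|u|^4)$. If $u$ is degenerate, it has rank three and determinant $\asymp|u|^2\det\Lambda_u\gg|u|^3$, and its rank two sublattices have determinant $\gg|u|$. It contributes $O(1+H^2/|u|+H^3/|u|^3)$. We now sum over $u$ using Lemma~\ref{l:D}.
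\end{proof}

\begin{lemma}\label{l:lines}
Let $S\le B^{1/2}$. There are $O(B^2S^2)$ points of $U(\QQ)$ with height at most $B$ that lie on $\PP(\ell_u)$ for some $u\in\cO^3$ with $0<|u|\le S$.
\end{lemma}

\begin{proof}
We may take $u$ to be reduced, and it is non-degenerate by the definition of $U$. The map $w\mapsto uw^*+wu^*$ has kernel $\QQ\sqrt{d_K}\,u$. On the quotient it multiplies lengths by $\asymp|u|$, and its elementary divisors are bounded. Hence $\ell_u\cap\cH(\ZZ)$ has rank two and determinant $\asymp|u|\det\Lambda_u$. It contributes $O(1+B^2D(u)/|u|^4)$ primitive vectors, and Lemma~\ref{l:D} completes the proof.
\end{proof}

We shall meet these lines in the following way. Suppose that $M(\y)\in L$ has rank two and that $y\in V$ is a non-zero isotropic vector. Expanding in a hyperbolic basis shows that
\begin{equation}\label{eq:online}
M(\y)\in\ell_u,\qquad\text{where } u=(h(y_i,y))_{i\le3}\ne0 .
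\end{equation}

\section{Three quadrics in twelve variables}

Let $\mathfrak M(Y)$ be the set of $\alpha=r+z/T^2$, where $r\in\QQ^3$ has denominator at most $Y$ and $|z|\le Y$. Let $\mathfrak m(Y)=[0,1]^3\setminus\mathfrak M(Y)$. We first show that large values on the minor arcs are negligible.

\begin{proposition}\label{p:large}
There is a constant $Y_0$ such that
\[
\int_{\mathfrak m(Y)}H_0(T,\alpha)\1_{H_0(T,\alpha)>Y}\,\mathrm d\alpha\ll Y^{-\delta}
\]
for $Y_0\le Y\le T^{1/4}$. Moreover $\int_{[0,1]^3}H_0(T,\alpha)\,\mathrm d\alpha\ll1$ for all $T\ge1$.
\end{proposition}

\begin{proof}
We have $H_0\ll T^6$, and $\mathfrak M(Y_0)\cap[0,1]^3$ has measure $O(T^{-6})$. So the second claim follows from the first.

The lattice $\sa_T\sn_\alpha\cO^6$ consists of the vectors $(\xi,\eta)=(u/T,T(c+A_\alpha u))$ with $u,c\in\cO^3$. The non-degenerate quadratic form $\langle\xi,\eta\rangle=\langle u,c\rangle$ is integral on it. Sufficiently short vectors therefore span a totally isotropic subspace, of dimension at most six. Put $\lambda=CY^{-1/6}$ with $C$ a large constant. If $H_0>Y$, it follows that there are $\gg\lambda^6H_0$ non-zero vectors of length at most $\lambda$. So the integral is $O(\lambda^{-6}\mathcal N)$, where
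\[
\mathcal N=\int_{\mathfrak m(Y)}\#\{(u,c):0<|u|\le S,\ |c+A_\alpha u|\le\rho,\ \langle u,c\rangle=0\}\,\mathrm d\alpha,
\]
with $S=\lambda T$ and $\rho=\lambda/T$.

Write $u=ku'$ with $k\ge1$ and $u'$ primitive. Let $\bar c$ be the image of $c$ in the Euclidean lattice $\cO^3/\Lambda_u$. As $\alpha$ runs over $[0,1]^3$, the vector $A_\alpha u$ is uniformly distributed modulo $\Lambda_u$. So a pair $(u,\bar c)$ contributes $O(\rho^{r}/\det\Lambda_u)$, where $r$ is the rank of $\Lambda_u$. It contributes nothing unless $|\bar c|\le\rho$.

\medskip\noindent\emph{Degenerate $u$.}
Sublattices of $\cO^3/\Lambda_u$ have determinant $\gg1/\det\Lambda_u$. Hence there are $O(1+\rho\det\Lambda_u)$ choices for $\bar c$. By Lemma~\ref{l:D}(i), the contribution is
\[
\ll\rho^2S^{1+\ve}+\rho^3S^{2+\ve}\ll T^{-1/2}.
\]

\medskip\noindent\emph{Non-degenerate $u$ with $\bar c\ne0$.}
The orthogonal complement of $\Lambda_u+\ZZ c$ under $\langle\,,\rangle$ is an isotropic plane $z$ containing $u$. It determines $\bar c$ up to scalars, and the shortest possible $\bar c$ has length $\asymp H(z)/\det\Lambda_u$. So a pair $(u,z)$ contributes $O(\rho^4/H(z))$, and only if $H(z)\ll\rho(S/k)^3\le(S/k)^2$. Given $z$ and $k$, there are then $O(S^2/(k^2H(z)))$ choices for $u'$. By Lemma~\ref{l:planes}, the contribution is
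\[
\ll\rho^4S^2\sum_{H(z)\ll\rho S^3}H(z)^{-2}\ll\rho^5S^5=\lambda^{10}.
\]

\medskip\noindent\emph{Non-degenerate $u$ with $\bar c=0$.}
Here $c=-A_ru$ for some $r\in\QQ^3$ of denominator $O(kD(u))$, and $|\alpha-r|\ll\rho D(u)/|u|$. Since $\alpha\notin\mathfrak M(Y)$, we must have $D(u')>Y^{1/3}$ or $|u'|<SY^{-1/3}$. By \eqref{eq:detu} and Lemma~\ref{l:D}(ii), the contribution is
\[
\ll\rho^3\sum_{u'}\frac{S\,D(u')}{|u'|^4}\ll\lambda^6Y^{-\delta}.
\]
The three bounds together prove the proposition.
\end{proof}

\subsection*{Cancellation on the minor arcs}
Let $\Xi\subset\bG(\QQ)$ be a congruence subgroup preserving $\cO^6$. Let $\mu$ be the invariant probability measure on $\bG(\RR)/\Xi$.

\begin{lemma}\label{l:equi}
If $\alpha$ is uniform on $[0,1]^3$, then $\sa_T\sn_\alpha\Xi$ equidistributes with respect to $\mu$ as $T\to\infty$.
\end{lemma}

\begin{proof}
We use two facts. First, if a subgroup generated by unipotent one-parameter groups lies in no proper $\QQ$-subgroup of $\bG$, then its orbit through $\Xi$ is dense \cite{Ra}, \cite[Prop.~3.2]{Sh1}. Second, if a subgroup $\SL_2(\RR)$ has dense orbit, then expanding diagonal translates of any absolutely continuous probability measure on its unipotent subgroup converge to $\mu$ \cite[Thm.~1.4]{Sh2}.

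Suppose that the coordinates of $\alpha$ are algebraically independent. A $\QQ$-group containing $G_\alpha$ then contains $\sn(L^\perp)$ and $\sn^-(L')$, and equals $\bG$ by Lemma~\ref{l:lie}. So equidistribution holds on almost every ray from the origin, and we integrate over the rays.
\end{proof}

For a function $\phi=\prod_v\phi_v$ on $V^3(\Ad)$, let $\phi_T$ be obtained by replacing $\phi_\infty(\y)$ with $\phi_\infty(\y/T)$. Let $\sigma_v(\phi_v)$ be the usual local density of $q=0$ with weight $\phi_v$. If $\phi_v$ vanishes near $M(\y)=0$, this is its integral against the Leray measure.

\begin{proposition}\label{p:HL}
Fix $V$. Let $\phi$ be smooth and compactly supported, and let $\phi_\infty$ vanish near $M(\y)=0$. Then
\[
\lim_{T\to\infty}T^{-6}\sum_{\y\in V^3,\ q(\y)=0}\phi_T(\y)=\prod_v\sigma_v(\phi_v),
\]
and the product converges absolutely.
\end{proposition}

\begin{proof}
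Let $\phi_f=\prod_p\phi_p$. After rescaling, we may assume that $q$ is integral on its support. The Weil representation $\varrho$ of $\bG(\RR)$ acts on Schwartz functions on $V_\RR^3$ \cite{We1,Ku}. In it, $\sn(N)^{-1}$ multiplies by $e(\tr NM(\y))$, and $\sa_T^{-1}$ sends $\phi_\infty$ to $T^{-6}\phi_\infty(\cdot/T)$. The theta function
\[
\theta(x)=\sum_{\y\in V^3}\phi_f(\y)\,(\varrho(x^{-1})\phi_\infty)(\y)
\]
is continuous on $\bG(\RR)/\Xi$ for a suitable $\Xi$. The quantity we seek is the limit of $\int_{[0,1]^3}\theta(\sa_T\sn_\alpha)\,\mathrm d\alpha$. By \eqref{eq:weyl} and Proposition~\ref{p:large} we have
\begin{equation}\label{eq:L1}
\int_{[0,1]^3}|\theta(\sa_T\sn_\alpha)|\,\mathrm d\alpha\ll_\phi1 .
\end{equation}
Lemma~\ref{l:equi} now shows that $\theta\in L^1(\mu)$.

We claim that $\int\theta\,\mathrm d\mu=0$. As a functional of $\phi_\infty$, this integral is invariant under every $\sn(N)$. By the support condition and a partition of unity, $\phi_\infty$ is a finite sum of functions $(e(\tr NM(\y))-1)\phi'(\y)$ with $\phi'\in C_c^\infty$. This proves the claim.

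Let $\chi_Y$ be continuous and compactly supported, with values in $[0,1]$, and equal to $1$ where $\hgt(x\cO^6)\le Y$. Fix $Y$ and let $T\to\infty$. The integral of $\theta\chi_Y$ tends to $\int\theta\chi_Y\,\mathrm d\mu$. The integral of $\theta(1-\chi_Y)$ over $\mathfrak m(Y)$ is $O(Y^{-\delta})$, by Proposition~\ref{p:large}. The measure of the major arcs tends to zero, so we may ignore $\chi_Y$ on them. By Riemann summation, their contribution tends to the product of the singular series and the singular integral, both truncated at $Y$. The same calculation applied to \eqref{eq:L1} shows that the series and the integral converge absolutely. We conclude by letting $Y\to\infty$.
\end{proof}

\section{A uniform upper bound}

We now let $V$, its admissible norm and the lattice $\Gamma\subset V^3$ all vary. Say that $\Gamma$ has \emph{complexity at most $Q$} if there is an orthogonal basis $e_1,e_2$ of $V$ with $|e_i|\le Q$ and $h(e_i)\in\ZZ$, and a positive integer $m\le Q$, such that
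\[
m(\cO e_1+\cO e_2)^3\subset\Gamma\subset m^{-1}(\cO e_1+\cO e_2)^3 .
\]

\begin{proposition}\label{p:uniform}
Let $\Gamma$ have complexity at most $Q\ge2$, and let $1\le T_0\le\min(T,Q)$. Then
\[
\#\{\y\in\Gamma:|\y|\le T,\ q(\y)=0\}\ll Q^\ve\,(T/T_0)^6\,\#\{\y\in\Gamma:|\y|\le T_0\}.
\]
\end{proposition}

We need a local estimate. Let $\pi$ be the $\bG$-equivariant projection of $\bigwedge^kV_\RR^6$ onto the complement of the $\bG$-invariant vectors, where exterior powers are taken over $\RR$. Put $\psi(v)=\|v\|^{-\beta}\|\pi v\|^{-\gamma}$.

\begin{lemma}\label{l:local}
Let $0<\beta<\frac12$, and let $\gamma>0$ be small in terms of $\beta$. For $R\ge1$ and decomposable $v$ with $\pi v\ne0$, we have
\[
\int_{[0,1]^3}\psi(\sa_R\sn_\alpha v)\,\mathrm d\alpha\ll_{\beta,\gamma}R^{-\gamma}\psi(v).
\]
\end{lemma}

\begin{proof}
Let $W$ be the $k$-dimensional space defined by $v$. The ratio $\Phi(\alpha)=\|v\|/\|\sa_R\sn_\alpha v\|$ is comparable to the volume of
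\[
\mathcal C_\alpha=\{(\xi,\eta)\in W:|\xi|\le R,\ |\eta+A_\alpha\xi|\le1/R\}.
\]
Symmetric convex bodies satisfy $\vol\mathcal C\vol\mathcal C'\ll\vol(\mathcal C+\mathcal C')\vol(\mathcal C\cap\mathcal C')$. The body $\mathcal C_\alpha+\mathcal C_{\alpha'}$ has volume $O(R^k)$. On $\mathcal C_\alpha\cap\mathcal C_{\alpha'}$, both $\eta+A_\alpha\xi$ and $A_{\alpha-\alpha'}\xi$ are $O(1/R)$. The map $A_{\alpha-\alpha'}$ is bounded on $V_\RR^3$ and has determinant $\Delta(\alpha-\alpha')^4$. So the intersection has volume $O(R^{-k}\Delta(\alpha-\alpha')^{-4})$, and
\[
\Phi(\alpha)\Phi(\alpha')\ll\Delta(\alpha-\alpha')^{-4}.
\]
The set where $\Phi>\lambda$ therefore lies in a translate of the set where $|\Delta|\ll\lambda^{-1/2}$. Since $\Delta$ is non-singular, $|\Delta|^{-s}$ is locally integrable for $s<1$. Hence $\int\Phi^{\beta'}\mathrm d\alpha\ll1$ for every $\beta'<\frac12$.

Next let $w=\pi v$, and let $P_w(\alpha)$ be the component of $\sn_\alpha w$ on which $\sa_R$ has positive weight. We claim that this polynomial is not identically zero. By Lemma~\ref{l:lie}, some $G_\alpha$ does not fix $w$. Let $w'\ne0$ be the component of $w$ in the non-trivial representations of $G_\alpha$. The leading coefficient in $s$ of $\sn_{s\alpha}w'$ is fixed by $\sn_\alpha$, so it is a sum of vectors of positive weight. This proves the claim.

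By linearity, $\sup_{[0,1]^3}\|P_w\|\gg\|w\|$. Since $\|\sa_R\sn_\alpha w\|\ge R\|P_w(\alpha)\|$ and $P_w$ has bounded degree, we get $\int\|\sa_R\sn_\alpha w\|^{-\gamma'}\mathrm d\alpha\ll(R\|w\|)^{-\gamma'}$ for small $\gamma'>0$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
Write $H=H_\Gamma$. It is periodic in $\alpha$, and $\EE$ will denote the mean value in $\alpha$. Let $n_0$ be the number of $\y\in\Gamma$ with $|\y|\le T_0$. By transference, a ball of radius $1/T_0$ contains $O(n_0T_0^{-12}\det\Gamma)$ points of $\Gamma^*$. So
\[
H_1=\sup_\alpha H(T_0,\alpha)\ll n_0^2T_0^{-12}\det\Gamma .
\]
By \eqref{eq:weyl}, it suffices to prove that $\EE H(T,\cdot)^{1/2}\ll Q^\ve H_1^{1/2}$. The complexity bound and Proposition~\ref{p:large} give
\begin{equation}\label{eq:crude}
H^{1/2}\le Q^{O(1)}H_0,\qquad \EE H^{1/2}\le Q^{O(1)}.
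\end{equation}

\medskip\noindent\emph{Moments below $\frac12$.}
We first show that
\begin{equation}\label{eq:beta}
\EE H(T,\cdot)^\beta\ll_\beta Q^\ve H_1^{1/2}\qquad(0<\beta<\tfrac12,\ T\ge T_0).
\end{equation}
We choose constants $C$, $\gamma$, $R$ in this order, with $C$ and $R$ large and $\gamma$ small. Implied constants may depend on them, but the exponents $O(1)$ and $O(\gamma)$ do not depend on $C$ or $R$.

Let $\Lambda$ lie in the $\bG(\RR)$-orbit of $\Gamma\oplus\Gamma^*$. Call a primitive sublattice $W$ \emph{fixed} if $\pi v_W=0$. Then $\|v_W\|$ is constant along the orbit, so $\|v_W\|^{-1}\le H_1$. The map $\pi$ is defined over $\QQ$ in the basis $e_1,e_2$, and it commutes with $\bG$. Hence some integer multiple $m'\pi$ with $1\le m'\le Q^{O(1)}$ preserves $\bigwedge^k\Lambda$. Non-zero vectors of $\bigwedge^k\Lambda$ have length $\gg\hgt(\Lambda)^{-1}$. So if $W$ is not fixed, then
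\begin{equation}\label{eq:psi}
\psi(v_W)\ll(Q^{O(1)}\hgt(\Lambda))^\gamma\|v_W\|^{-\beta}.
\end{equation}

For $0<\omega<1$ and $W$ of rank $k$, put $\omega_W=\omega^{k(24-k)}$. Define
\[
f(\Lambda)=\max\Big(H_1^\beta,\ \max_{W\text{ not fixed}}\omega_W\psi(v_W)\Big).
\]
Every $W$ satisfies $\omega_W\|v_W\|^{-\beta}\ll f(\Lambda)$. Indeed, this is clear if $W$ is fixed or $\|v_W\|\ge1$, and otherwise $\|\pi v_W\|\ll1$.

Suppose that $\hgt(\Lambda)\le Q^C$. Let $\mathcal F$ consist of the non-fixed $W$ for which $\omega_W\psi(\sa_R\sn_\alpha v_W)$ exceeds $f(\Lambda)/4$ at some $\alpha\in[0,1]^3$. By \eqref{eq:psi}, such a $W$ has
\[
\omega_W\|v_W\|^{-\beta}\gg f(\Lambda)/\Theta,\qquad\Theta=Q^{(C+O(1))\gamma}.
\]
Suppose that $W,W'\in\mathcal F$ are not nested. We have
\[
\|v_{W\cap W'}\|\|v_{W+W'}\|\le\|v_W\|\|v_{W'}\|,\qquad
\omega_{W\cap W'}\,\omega_{W+W'}\ge\omega^{-2}\omega_W\omega_{W'}.
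\]
These give $\omega\Theta\gg1$. We take $\omega$ to be a small constant multiple of $1/\Theta$. Then $\mathcal F$ is a chain, with at most $23$ members. For large $R$, Lemma~\ref{l:local} yields
\[
\int_{[0,1]^3}f(\sa_R\sn_\alpha\Lambda)\,\mathrm d\alpha\le\tfrac12f(\Lambda)+H_1^\beta .
\]
If instead $\hgt(\Lambda)>Q^C$, the left hand side is $O(H_1^\beta+Q^{O(\gamma)}\hgt(\Lambda)^{\beta+\gamma})$, by \eqref{eq:psi}.

Put $I(T)=\EE f(\sa_T\sn_\alpha(\Gamma\oplus\Gamma^*))$. By \eqref{eq:crude} we have $Q^{O(\gamma)}\EE(H^{\beta+\gamma}\1_{H>Q^C})\le1$, if $C$ is large in terms of $\beta$ and $2\gamma\le\frac12-\beta$. Since $\sa_R\sn_{\alpha'}\sa_T\sn_\alpha=\sa_{RT}\sn_{\alpha+\alpha'/T^2}$, we deduce that
\[
I(RT)\le\tfrac12I(T)+O(H_1^\beta).
\]
Also $I(T_0)\ll Q^{O(\gamma)}H_1^{1/2}$, so the same bound holds for all $T\ge T_0$. Finally $H^\beta\ll\omega^{-144}f$, and \eqref{eq:beta} follows on taking $\gamma$ small.

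\medskip\noindent\emph{The moment $\frac12$.}
On taking $\beta$ near $\frac12$, we see from \eqref{eq:beta} that any set on which $H\le Q^{O(1)}$ makes an acceptable contribution. In particular we are done if $T\le Q^{O(1)}$.

Let $Y$ be a large fixed power of $Q$, let $T_1$ be a much larger one, and assume that $T\ge T_1$. The set where $H_0\le Y$ is acceptable. The rest of the minor arcs contributes $Q^{O(1)}Y^{-\delta}\ll1$, by \eqref{eq:crude} and Proposition~\ref{p:large}.

On $\mathfrak M(Y)$ we have $\sa_T\sn_\alpha=\sn_z\sa_T\sn_r$. The lattice $\sn_r(\Gamma\oplus\Gamma^*)$ meets $\{\eta=0\}$ in a lattice $\Gamma_r$ of rank $12$, with a basis of length $(QY)^{O(1)}$. All its other vectors have $|\eta|\ge(QY)^{-O(1)}$. So for $T\ge T_1$ we have
\[
H(T,r+z/T^2)\asymp T^{12}/\det(\sn_z\Gamma_r).
\]
Since $\mathrm d\alpha=T^{-6}\mathrm dz$, the contribution of $\mathfrak M(Y)$ to $\EE H^{1/2}$ is comparable to its value at $T=T_1$. That value has already been bounded.
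\end{proof}

\section{The contribution from the singular locus}

For a primitive $M\in\cH(\ZZ)$ of rank two, let $g(M)$ be the largest integer coprime to $\cS$ that divides $M^\#$. The aim of this section is the following sieve estimate.

\begin{proposition}\label{p:tail}
For $B,G\ge1$, there are $O(B^3G^{-\delta})$ points of $U(\QQ)$ with height at most $B$ and $g(M)\sim G$.
\end{proposition}

In what follows $g$ is always coprime to $\cS$. The set $\Sigma(\ZZ/g\ZZ)$ has $O(g^{1+\ve})$ elements. Each has the form $[\sigma\sigma^*]$ with $\sigma\in(\cO/g\cO)^3$ unimodular, and we denote it simply by $\sigma$.

\subsection*{Auxiliary estimates}
Let $\mathcal R(G,B)$ count pairs $(g,M)$, where $g\sim G$ and $M\in\cH(\ZZ)$ is primitive and singular, with $|M|\le B$ and $[M]\bmod g\in\Sigma(\ZZ/g\ZZ)$. We do not assume that $M\in L$.

\begin{lemma}\label{l:R}
We have $\mathcal R(G,B)\ll G^{1+\ve}B^2$ if $B\le G$, and $\mathcal R(G,B)\ll G^{20/7+\ve}(B/G)^9$ if $B\ge G$.
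\end{lemma}

\begin{proof}
The matrix $M$ lies in one of $O(G^{2+\ve})$ lattices $\cH_\sigma=\ZZ\sigma\sigma^*+g\cH(\ZZ)$. A sublattice of $\cH_\sigma$ of rank $k$ has determinant $\gg g^{k-1}$. For $B\le G$ each lattice therefore contributes $O(1+B^2/G)$. This suffices unless $B^2/G$ is small. In that case the congruences force $[M]\in\Sigma(\QQ)$, and there are $O(B^2)$ such $M$.

For $B\ge G$, each lattice has $O(B^9/G^8)$ points of size $O(B)$. Suppose that it contains a non-singular $E$ with $|E|\le G^{6/7}$. A line in the direction $E$ contains at most three singular matrices. By considering $M+jE$ for $0\le j\le G^{1/7}$, we save a factor $G^{1/7}$.

If there is no such $E$, then the last minimum of $\cH_\sigma\cap L$ is $\gg G^{6/7}$. By transference, some non-zero integral linear form $l$ on $L(\ZZ)$ with $|l|\ll G^{1/7}$ vanishes at $\sigma\sigma^*$ modulo $g$. Let $k$ be its content. For each $p\mid g$ with $p\nmid k$ there are at most six choices for $\sigma$ modulo $p$. So $l$ accounts for
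\[
\ll kG^\ve\sum_{g\sim G}\frac{g}{\operatorname{rad}(g)}\ll kG^{1+\ve}
\]
lattices. Summing over $l$ gives $O(G^{13/7+\ve})$ lattices, and we again save $G^{1/7}$.
\end{proof}

Now let $h=\diag(1,e)$, where $e\ne0$ is an integer with $v_p(e)\le1$ for $p\in\cS$. On $\SU(V)(\QQ_p)$ we use the Haar measure that gives volume one to the stabiliser of $\cO_p^2$. On $V_\RR$ we use the admissible norm $(|a|^2+|e||b|^2)^{1/2}$, and on $\SU(V)(\RR)$ a fixed Haar measure transported from $\diag(1,\pm1)$.

\begin{lemma}\label{l:orbit}
The volume of $\SU(V)(\Ad)/\SU(V)(\QQ)$ is $O(|e|^{1+\ve})$. Let $y\in V_v$ have $h(y)=n\ne0$.
\begin{enumerate}
\item[(i)] If $v=\infty$, the set $\{x:|xy|\le T\}$ has measure $O(T^2/|n|)$.
\item[(ii)] If $v=p$ and $j=v_p(n)\ge0$, the set $\{x:xy\in\cO_p^2\}$ has measure $O((j+1)p^j)$. The measure is $1$ if $j=0$ and $p\notin\cS$.
\item[(iii)] If in addition $p\notin\cS$ and $p\parallel e$, the set $\{x:xy\in p\cO_p\oplus\cO_p\}$ has measure $O((j+1)p^{j-1})$.
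\end{enumerate}
\end{lemma}

\begin{proof}
Identify $V$ with a quaternion algebra with reduced norm $h$. Then $\SU(V)$ is the sphere $h=1$, and the Leray measure is a Tamagawa measure. Let $\delta_p(n)$ be the density of $\Nm a+e\Nm b=n$ with $a,b\in\cO_p$. For $p\notin\cS$ we have $\delta_p(1)=1-p^{-2}$ if $p\nmid e$, and $\delta_p(1)=1-\chi(p)/p$ otherwise. For $p\in\cS$ we have $\delta_p(1)\gg1$. Our real measure is $\asymp|e|$ times the Leray measure. The first claim follows, since the Tamagawa number is one \cite{We2}.

The map $x\mapsto xy$ identifies $h=1$ with $h=n$, and multiplies Leray measure by $|n|_v$. This gives (i), and shows that the measure in (ii) is $p^j\delta_p(n)/\delta_p(1)$. The equation $\Nm a=m$ has density $O(1+v_p(m))$. Integrating over $b$ gives $\delta_p(n)\ll j+1$. Units are norms for $p\notin\cS$, which completes (ii). For (iii), note that $p\cO_p\oplus\cO_p$ has index $p^2$ and carries the form $p\diag(p,e/p)$. The density is therefore $p^{-1}\delta_p(n/p)$.
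\end{proof}

\subsection*{Proof of Proposition~\ref{p:tail}}
Put $\kappa=1/200$ and $T_0=G^{1/2+\kappa}$. We may assume that $G\ll B^2$.

\medskip\noindent\emph{Large $G$.}
Suppose that $G>B^{1.01}$. There are $O((B^2/G)^3)=O(B^{2.97})$ choices for the rank one integral matrix $M^\#/g(M)$. Each determines the point of $U$. Indeed, two points with the same kernel span a line on which all the minors are multiples of one binary quadratic form, and such a line is a secant or tangent of $\Sigma$.

If $G\le B^{1.01}$ and $T_0^2>B$, we use $\mathcal R(G,O(T_0^2))\ll G^{20/7+18\kappa+\ve}\ll B^{2.98}$. From now on $T_0^2\le B$. By Lemma~\ref{l:lines}, we may discard all points on lines $\PP(\ell_u)$ with $|u|\le B^{1/2}G^{-\kappa}$.

\medskip\noindent\emph{Passage to lattices.}
Let $M$ be a remaining point, with $g=g(M)$. For $p\notin\cS$ it is equivalent over $\cO_p$ to $\diag(1,g,0)$. Hermitian spaces are classified by determinant and signature. By the choice of $\cS$, one of $\pm M$ therefore has type $V=\diag(1,tg)$, where $t$ is a square-free integer composed of primes in $\cS$. There are $O(1)$ values of $t$, and we fix one.

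For $\sigma\in\Sigma(\ZZ/g\ZZ)$ and $x=(x_\infty,x_f)\in\SU(V)(\Ad)$, put
\begin{align*}
\cL_x&=\{y\in V:x_fy\in\widehat\cO^2\},\\
\Gamma_{\sigma,x}&=\{\y\in\cL_x^3:\ x_f\y=(u,w)\text{ with }u\in\cO\sigma+g\widehat\cO^3\}.
\end{align*}
We give these lattices the admissible norm $|x_\infty y|$. They are unchanged when $x_f$ is multiplied on the left by an element stabilising $\widehat\cO^2$, since such an element preserves the radical of $h$ modulo $g$.

At $p\notin\cS$ we can write $M=uu^*+tg\,ww^*$ with $u,w\in\cO_p^3$, and then $u$ is a multiple of $\sigma$ modulo $g$, where $\sigma$ is the reduction of $M$. At $v\in\cS$ we use \eqref{eq:lift}. These local lifts differ from a rational lift by an element of $\Un(V)(\Ad)$. We can make its determinant $1$ by multiplying the rational $w$ by an element of $K^1(\QQ)$, and the local ones by an element of $\Omega^1$. We then clear a bounded denominator supported on $\cS$.

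This attaches to $M$ a vector $\y\in\Gamma_{\sigma,x}$ with $q(\y)=0$ and length at most $T$, where $T\asymp B^{1/2}$ and $T\ge T_0$. This holds for a set of $x\in\SU(V)(\Ad)$ of measure $\gg1$.

Suppose that $y\in\cL_x$ is non-zero and isotropic, with $x_fy=(a,b)$. Then $\Nm a=-tg\Nm b$, so $a$ lies in an ideal $\mathfrak a$ of norm $g$. The vector in \eqref{eq:online} has entries in $\bar{\mathfrak a}$ and length $O(T|y|)$. Its $K$-line thus has a reduced vector of length $O(T|y|g^{-1/2})$. As $M$ was not discarded, $|y|\ge c_0G^{1/2-\kappa}$ for a constant $c_0>0$. Let $\Omega_g\subset\SU(V)(\Ad)/\SU(V)(\QQ)$ be the set of $x$ for which this inequality holds for every non-zero isotropic $y\in\cL_x$.

For $x\in\Omega_g$, the lattice $\cL_x$ has determinant $\asymp g$ and minimum $\gg1$, and $h$ is integral on it. So $\Gamma_{\sigma,x}$ has complexity $(2G)^{O(1)}$. Proposition~\ref{p:uniform} shows that the number of remaining points is
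\[
\ll\frac{B^3\,\mathcal J}{G^{3+6\kappa-\ve}},\qquad
\mathcal J=\sum_{g\sim G}\sum_\sigma\int_{\Omega_g}\#\{\y\in\Gamma_{\sigma,x}:|\y|\le T_0\}\,\mathrm dx .
\]
It remains to prove that $\mathcal J\ll G^{3+4\kappa+\ve}$.

\medskip\noindent\emph{Terms with $M(\y)=0$.}
By Lemma~\ref{l:orbit}, the vector $\y=0$ contributes $O(G^{3+\ve})$. For the other terms, fix $g$ and $x$. Each $y_i$ is isotropic, and so lies in one of the $O(G^\ve)$ sublattices $\{a\in\mathfrak a\}$. On these $h$ is divisible by $g$, so their minima are $\gg G^{1/2-\kappa}$. This leaves $O(G^{24\kappa+\ve})$ choices for $\y$.

Take $y_i\ne0$, with $x_fy_i=(a,b)$, and let $m$ be the largest divisor of $g$ dividing $a$. Since $m^2\mid g\Nm b$, the vector $y_i$ is divisible by an ideal of norm at least $m^2/g$. This gives an isotropic vector of length $O(T_0g^{1/2}/m)$, whence $m\ll G^{1/2+2\kappa}$. By Lemma~\ref{l:geom}(i), $\y$ determines $\sigma$ modulo $g/m$. So there are $O(G^{1/2+26\kappa+\ve})=O(G)$ pairs $(\y,\sigma)$, and these terms also contribute $O(G^{3+\ve})$.

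\medskip\noindent\emph{Terms with $M(\y)\ne0$.}
We drop the condition $x\in\Omega_g$ and unfold. By Witt's theorem, an $\SU(V)(\QQ)$-orbit of $\y=(u,w)$ is determined by $M(\y)$ and $u\times w$, and its stabiliser is trivial. If the orbit contributes, then $u\times w$ is integral and has size $O(T_0^2)$. By \eqref{eq:gram} and the divisor bound, each $M(\y)$ arises from $O(G^\ve)$ such orbits.

Write $M(\y)=cM'$ with $M'$ primitive, so that $c|M'|\ll T_0^2$. Put $d=\gcd(c,g)$ and $g=dg'$. Then $M'$ reduces to $\sigma$ modulo $g'$. Let $d_2$ be the part of $d$ supported on primes $p$ with $p^2\mid g$.

We bound the integral over $x$ at each place by applying Lemma~\ref{l:orbit} to a vector $y=\sum\bar\xi_iy_i$, for which $h(y)=c\,\xi^*M'\xi$. At infinity we choose a bounded $\xi$ with $|\xi^*M'\xi|\gg|M'|$, and get $O(T_0^2/(c|M'|))$. At $p$ we choose an integral $\xi$ that minimises $v_p(\xi^*M'\xi)$. We get $O((j+1)p^j)$ with $j=v_p(c)$, and at most $1$ if $j=0$ and $p\notin\cS$.

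There are $O(p^{v_p(d)})$ choices for $\sigma$ at $p$. When $p\parallel g$ and $p\mid c$ we can recover this loss. The form $M'$ vanishes modulo $p$ on $\{\xi:\xi^*\sigma=0\}$ only if $M'\equiv\sigma w^*+w\sigma^*$ for some $w$. One of the two projections of $\sigma$ then lies in the column or row space of $M'$. By Lemma~\ref{l:geom}(i), this happens for $O(1)$ points $\sigma$. For every other $\sigma$ we may take $\xi^*\sigma\equiv0$, and Lemma~\ref{l:orbit}(iii) saves a factor $p$.

Altogether, a pair $(g,cM')$ contributes $O(G^\ve d_2T_0^2/|M'|)$. There are $O(T_0^2/(d|M'|))$ choices for $c$. Each prime factor of $d_2$ divides $g'$ or divides $d_2$ twice. So $d_2$ takes $O(G^\ve(G/g')^{1/2})$ values, and
\[
\sum_{d\sim G/g'}d_2/d\ll G^\ve(G/g')^{1/2}.
\]
Putting $g'\sim G'$ and $|M'|\sim B'$, we find that these terms contribute
\[
\ll G^\ve T_0^4\max_{\substack{G'\ll G\\ B'\ll G'G^{2\kappa}}}\Big(\frac G{G'}\Big)^{1/2}\frac{\mathcal R(G',2B')}{B'^2}
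\ll G^\ve T_0^4\,(G+G^{6/7+14\kappa}),
\]
by Lemma~\ref{l:R}. This is $O(G^{3+4\kappa+\ve})$, as required.\qed

\section{The main term}

Let $N_V(B)$ count primitive $M\in L(\ZZ)$ of type $V$ with $[M]\in U$ and $B/2<\|M\|\le B$. On rank two matrices in $L\otimes\QQ_v$ of type $V_v$, define a function $w_v$ as follows. We let $w_p$ indicate the primitive matrices, and $w_\infty$ those with $[M]\in U$ and $\frac12<\|M\|\le1$. Put $\sigma_v(V)=\int w_v\,\mathrm d\omega_v$.

\begin{proposition}\label{p:V}
For each $V$ we have
\[
\lim_{B\to\infty}B^{-3}N_V(B)=2L(1,\chi)\,\sigma_\infty(V)\prod_p\Big(1-\frac{\chi(p)}p\Big)\sigma_p(V).
\]
\end{proposition}

\begin{proof}
Take $h=\pm\diag(1,e)$ with $e\in\ZZ$, and put $T=B^{1/2}$. Let $P$ exceed $|e|$ and the primes in $\cS$. We count $\infty$ among the places $v\le P$.

The map $\y\mapsto M(\y)$ is a $\Un(V)$-torsor over the smooth part of the cone over $X$. That cone is normal, so its smooth part has only constant units. We may therefore choose a rational invariant form on $\Un(V)$ whose product with the Leray form of the cone is the Leray form of $q=0$. For $v\le P$ we use the measure it defines. For $p>P$ we give the stabiliser of $\cO_p^2$ volume one. Under the invariant form, this stabiliser has volume $(1-\chi(p)/p)(1-p^{-2})$ for large $p$. Since $\Un(V)$ has Tamagawa number two \cite{We2}, for large $P$ we have
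\begin{equation}\label{eq:tam}
\vol\big(\Un(V)(\Ad)/\Un(V)(\QQ)\big)=2L(1,\chi)\prod_{p\le P}\Big(1-\frac{\chi(p)}p\Big)\prod_{p>P}(1-p^{-2})^{-1}.
\end{equation}

For $v\le P$, let $\phi_v^0\ge0$ be continuous, compactly supported and equal to $1$ on a large ball. The integral $f_v^0(M(\y))=\int_{\Un(V_v)}\phi_v^0(x\y)\,\mathrm dx$ is continuous on matrices of rank two. By \eqref{eq:lift} it is bounded below where $w_v\ne0$. Put
\[
\phi_v(\y)=\phi_v^0(\y)\,w_v(M(\y))/f_v^0(M(\y)),
\]
extended by zero. On the smooth variety $\{q=0,\ M(\y)\ne0\}$, this function is bounded, compactly supported and continuous almost everywhere. Its integral is $\sigma_v(V)$. For $p>P$, let $\phi_p$ be the indicator function of $\cO_p^6$. Approximating from above and below shows that Proposition~\ref{p:HL} holds for $\phi=\prod\phi_v$ and for each of its translates $\phi(x\,\cdot)$.

For $M=M(\y)$ put $f(M)=\int_{\Un(V)(\Ad)}\phi_T(x\y)\,\mathrm dx$. Then
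\begin{equation}\label{eq:unfold}
\sum_Mf(M)=\int_{\Un(V)(\Ad)/\Un(V)(\QQ)}\ \sum_{q(\y)=0}\phi_T(x\y)\,\mathrm dx .
\end{equation}
If no prime $p>P$ divides $M^\#$, then $f(M)$ is $1$ or $0$ according as $M$ is counted by $N_V(B)$ or not.

In general write $M=cM'$ with $M'$ primitive. At $p>P$, the determinant of $x$ multiplies $u\times w$, which must remain integral. This leaves at most $1+v_p(c^2g(M'))$ classes for it modulo $K^1(\ZZ_p)$. So Lemma~\ref{l:orbit}(ii) gives $f(M)\ll c^{1+\ve}g(M')^\ve$, uniformly in $P$. By Proposition~\ref{p:tail}, the matrices with $c>P$ or $g(M')>P$ contribute $O(B^3P^{-\delta})$, both to \eqref{eq:unfold} and to $N_V(B)$.

On a compact set of $x$, the inner sum in \eqref{eq:unfold} is dominated by a single sum of the same kind. We may therefore apply Proposition~\ref{p:HL} under the integral there. Let $\eta>0$. By Mahler's criterion, outside a large enough compact set the lattice $\cL_x$ has an arbitrarily short non-zero vector, which must be isotropic. By \eqref{eq:online}, every $M$ that occurs there lies in some $\ell_u$ with $u\in\cO^3$ and $0<|u|\le\eta T$. By Lemma~\ref{l:lines}, this region contributes $O(B^3(\eta^2+P^{-\delta}))$.

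Finally $\prod_{p>P}\sigma_p(\phi_p)\to1$ as $P\to\infty$, by absolute convergence. The result follows from \eqref{eq:tam}, on letting first $B\to\infty$, then $\eta\to0$ as the compact set grows, and then $P\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Points with bounded $g(M)$ have finitely many types. So Proposition~\ref{p:tail} allows us to sum Proposition~\ref{p:V} over all $V$.

Consider collections of local spaces $(V_v)$ with $\iota_v=1$ for almost all $v$. By Landherr's theorem, such a collection comes from a global space if and only if $\prod_v\iota_v=1$, and that space is unique. We may therefore replace the factor $2$ by $1+\prod_v\iota_v$ and sum over all collections. By \eqref{eq:sigma} the sum converges absolutely, and it factorises into the two products in the theorem. Its value is $2(1-2^{-3})c$. We divide by two to identify $\pm M$, and sum over dyadic ranges.

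For positivity, take $a\in K^3$ outside the divisor of vectors annihilated by a point of $\Sigma$. The Hermitian matrices with $Ma=0$ form a space of dimension four. It meets $L$ non-trivially, and so contains a matrix of $L$ of rank two. The type $V$ of that matrix has $\sigma_v(V)>0$ for all $v$.
\end{proof}

\section{The classification of \texorpdfstring{$(\diamond)$}{(diamond)}}

We now prove Theorem~\ref{t:diamond}. In this section $X$ is any geometrically integral cubic fourfold $F=0$, and $Y_{\mathbf b}$ is its section by $\mathbf b.\mathbf x=0$. For $\mathbf b\ne0$ in $\FF_p^6$ we have $S_p(\mathbf b)=p(1+p\#Y_{\mathbf b}-\#X)$, where points are counted over $\FF_p$. So $(\diamond)$ says that
\begin{equation}\label{eq:dia}
\#X-p\,\#Y_{\mathbf b}=O(p^2)
\end{equation}
for all hyperplanes outside a fixed hypersurface $\mathcal E$ in the dual space.

\subsection*{Planes give cancellation}
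Suppose that $X$ is covered by planes. Over a number field, there is a $\PP^2$-bundle $\mathcal P$ over a smooth projective surface $S$, with a surjection $\mathcal P\to X$ that is linear on the fibres. We reduce modulo a large prime and use $\ell$-adic cohomology over $\overline\FF_p$.

For $\mathbf b$ outside a fixed hypersurface, $Y=Y_{\mathbf b}$ is transverse to $X$ in the sense that there is a Gysin sequence
\[
\cdots\to H^i(X)\to H^i(X\setminus Y)\to H^{i-1}(Y)(-1)\to H^{i+1}(X)\to\cdots .
\]
This follows from purity for the universal hyperplane section and generic base change. Thus $\#X-p\#Y$ is the alternating trace of Frobenius on $H^*(X\setminus Y)$. These groups have bounded dimension. They vanish for $i>4$, since $X\setminus Y$ is affine, and they have weights at most $4$ for $i\le3$. So \eqref{eq:dia} holds if the kernel of $H^3(Y)\to H^5(X)(1)$ has weights at most $2$.

For general $\mathbf b$ the hyperplane contains no fibre of $\mathcal P$, so the inverse image $\mathcal P_{\mathbf b}$ of $Y$ is a $\PP^1$-bundle over $S$. By the projective bundle formula, the Gysin map $H^3(\mathcal P_{\mathbf b})\to H^5(\mathcal P)(1)$ is injective. Our kernel therefore lies in the kernel of $H^3(Y)\to H^3(\mathcal P_{\mathbf b})$. That kernel has weights at most $2$, by cohomological descent and \cite{De}. This proves $(\diamond)$.

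\subsection*{Isolated singularities}
Conversely, assume \eqref{eq:dia}. Cubic threefolds are covered by lines, so cones are covered by planes. We may thus assume that $X$ is not a cone. This means that no point lies on all the tangent hyperplanes of $X$. Everything below is defined over a number field, and $p$ is a large prime that splits completely in it.

Suppose that $X$ has only finitely many singular points. The closure of a general fibre of the Gauss map is a linear space. If it had positive dimension, it would contain a singular point, and $X$ would be a cone. So the Gauss map is birational, and a general tangent hyperplane cuts out a cubic threefold with a single node.

Take a general pencil through this hyperplane. The vanishing cycle of the node is non-zero, because the vanishing cycles of a smooth cubic threefold are conjugate and span $H^3$. So the sheaf formed by the $H^3(Y_{\mathbf b})$ along the pencil has a transvection as local monodromy. It is pure of weight three, and hence geometrically semisimple \cite{De}. Exactly one geometric constituent is ramified at our hyperplane. That constituent has multiplicity one and is defined over $\FF_p$. By the orthogonality of trace functions, $\#Y_{\mathbf b}$ has variance $\gg p^3$ along the pencil. This contradicts \eqref{eq:dia}.

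\subsection*{Projection from a singular point}
Thus $X$ is singular along some irreducible curve $C$. Let $x\in X(\overline\QQ)$ be general. The tangent hyperplane at $x$ meets $C$ in a point $P$, and the line $xP$ lies in $X$. Since $X$ is not a cone, $P$ avoids any finite set given in advance. We may therefore assume that the hyperplanes through $P$ do not all belong to $\mathcal E$.

Move $P$ to $(1:0:\dots:0)$, so that $F=x_0Q+R$ with $Q,R$ coprime forms in $x_1,\dots,x_5$. The lines of $X$ through $P$ are parametrised by the surface $S=\{Q=R=0\}\subset\PP^4$. For a hyperplane $H\subset\PP^4$, the corresponding section $Y$ has
\[
\#Y=1+\#\PP^3-\#(\{Q=0\}\cap H)+p\,\#(S\cap H).
\]
For general $H$, the third term is independent of $H$ up to $O(p)$. By \eqref{eq:dia}, $\#(S\cap H)$ is constant up to $O(1)$ outside a hypersurface $\mathcal E'$.

\begin{lemma}\label{l:KC}
Each irreducible component of $S$ is covered by lines or is a projection of the Veronese surface.
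\end{lemma}

\begin{proof}
The Kronecker--Castelnuovo theorem \cite{Ca} states that an irreducible surface in $\PP^3$ with a two-dimensional family of reducible plane sections is ruled or is a projected Veronese surface. (See \cite{Lv} for the related theorem of Zak on vanishing cycles.) By a general projection, it suffices to show that each component $S_1$, other than a plane, has reducible sections along a hypersurface of hyperplanes. Suppose that this fails.

Let $E_i(H)$ be the deviation of $\#(S_i\cap H)$ from its mean over all $H$, and let $E=\sum_iE_i$. Counting pairs of points and using the Lang--Weil estimate gives
\[
\sum_HE_i(H)E_j(H)=\1_{i=j}\,p^5+O(p^{9/2}).
\]
Outside $\mathcal E'$ we have $E=c_p+O(1)$, and the last display forces $c_p\ll p^{1/2}$.

By our supposition and Weil's bound, $E_1\ll p^{1/2}$ with $O(p^2)$ exceptions. These have $E_1\ll p$, apart from at most one hyperplane containing $S_1$. So $\sum_{H\in\mathcal E'}E_1^2\ll p^4$. Applying Cauchy's inequality on $\mathcal E'$ and on its complement, we get
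\[
p^5+O(p^{9/2})=\sum_H(E(H)-c_p)E_1(H)\ll p^{9/2}.
\]
This is a contradiction.
\end{proof}

If every component of $S$ is covered by lines, then the line $xP$ lies in a plane of $X$, and we have a plane through $x$.

Otherwise some component $S_1$ is a quartic projection of the Veronese surface. It spans $\PP^4$, since a hyperplane containing it would divide both $Q$ and $R$. The smooth projection to $\PP^4$ lies on no quadric. So the centre of projection is on the secant variety, and in suitable coordinates the ideal of $S_1$ is generated by
\[
Q_1=x_1^2-x_3x_5,\qquad Q_2=x_2^2-x_4x_5 .
\]
Then $F=l_1Q_1+l_2Q_2$ for linear forms $l_1,l_2$. A general point of $X$ lies on a threefold $\{sQ_1+tQ_2=0,\ tl_1=sl_2\}\subset X$. This is a quadric of rank at most four in $\PP^4$, and so it is a union of planes.

In both cases a general point of $X$ lies on a plane in $X$. The union of these planes is closed, which completes the proof of Theorem~\ref{t:diamond}.\qed

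\end{document}
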